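\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\goes}{\rightsquigarrow}

\begin{document}
\title{Period-Doubling Feigenbaum Julia Sets\\ of Positive Area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In degree $\ell$ there are $\ell-1$ stationary types of period doubling, at most one of which is real. We construct $(1-o(1))\ell$ complex solutions of the Feigenbaum equation with a critical point of order $\ell$ and prove that their Julia sets have positive area. In fact, as $\ell\to\infty$ these Julia sets fill the unit disk in measure. It follows that for every large $\ell$ there are period-doubling Feigenbaum polynomials $z^\ell+c$ with Julia sets of positive area. The proof is not computer-assisted.
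\end{abstract}

\section{Introduction}

This paper concerns non-real solutions of the Feigenbaum-Coullet-Tresser equation
\begin{equation}\label{eq:H}
\tau H^2(x)=H(\tau x),
\end{equation}
where $H^2=H\circ H$ and $H$ is the $\ell$-th power of a univalent function $E$. In terms of $g(z)=E(z^\ell)$, suitably normalized, it reads
\begin{equation}\label{eq:g}
g(g(\lambda z))=\lambda g(z),\qquad g(0)=1,\qquad \lambda^\ell=\tau^{-1}.
\end{equation}
A polynomial-like solution is a fixed point of renormalization of period two.

For even $\ell$ there is a real solution, with $\lambda<0$. Levin and \'Swi\c{a}tek investigated whether a high order $\ell$ forces its Julia set to have positive area. They proved that the area tends to $0$ as $\ell\to\infty$ \cite{LSm}. They also showed that it is positive exactly when the \emph{drift} of typical orbits towards small scales is positive, and that the drift has a finite limit \cite{LS}. The sign of the limit was left open.

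The real cascade is one of many. A hyperbolic component of the family $z^\ell+c$ has $\ell-1$ boundary points with multiplier $-1$, so there are $\ell-1$ stationary ways of doubling the period. We show that for most of them a high order does produce positive area. Write $D_r=\{|z|<r\}$, $\DD=D_1$, and $|Y|$ for the area of a set $Y$.

\begin{theo}\label{m1}
For every $\epsilon>0$ and every sufficiently large integer $\ell$ there are at least $(1-\epsilon)(\ell-1)$ polynomials $z^\ell+c$, no two affinely conjugate, each of which is hybrid equivalent to its own renormalization of period two and has a Julia set of positive area.
\end{theo}

\begin{theo}\label{m2}
For every $\epsilon>0$ there is $\kappa>0$ such that for all large $\ell$ the following holds for at least $(1-\epsilon)(\ell-1)$ indices $k\in\{0,\dots,\ell-2\}$.

(1) Equation~(\ref{eq:g}) has a polynomial-like solution $g(z)=E(z^\ell)$ of degree $\ell$ with
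\[ |\lambda|<1,\qquad \lambda=e^{2\pi ik/(\ell-1)}\bigl(1+O(\ell^{-1}\log\ell)\bigr). \]
Its Julia set $J(g)$ is connected and lies in the disk $|z|<1+2\ell^{-1}\log\ell$.

(2) For $0<r\le1$,
\[ |D_r\setminus J(g)|\le \ell^{-\kappa}\,r^{2+\ell^\kappa}. \]
In particular, $|J(g)|\to\pi$ as $\ell\to\infty$.

(3) Solutions with different indices are not hybrid equivalent.
\end{theo}

By the rigidity theorem of \cite{Ch}, a stationary type contains at most one conjugacy class of polynomials with a priori bounds. So Theorem~\ref{m1} accounts for all but $o(\ell)$ of the types. This remark is not used in the proofs. The real type is not among those we treat, and we do not determine the sign of the limit drift of \cite{LS}.

The first polynomial Julia sets of positive area are due to Buff and Ch\'eritat \cite{BC}. Feigenbaum examples were found by Avila and Lyubich \cite{AL} for primitive combinatorics and by D.~Dudko and Lyubich \cite{DL} for satellite combinatorics. These are quadratic and require very large renormalization periods. For the simplest combinatorics the known results go the other way. Computer-assisted proofs give zero area for quadratic period doubling \cite{DS} and for the quartic Fibonacci map \cite{Z}. The idea of obtaining positive measure from a high critical order and a random walk on scales comes from \cite{BKNS}, on the interval, and from \cite{NS}, where the planar argument has a gap. Complex cascades of $z^\ell+c$ were studied numerically in \cite{BQT}.

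\paragraph{Outline.}
As in the real case, $E$ linearizes the associated map $G(w)=H(w/\tau)$ at a fixed point with multiplier $\lambda$. For the real solution this point is almost parabolic, and long jumps of orbits towards small and large scales nearly cancel. For most $k$ we find instead that $G$ is close to an exponential map and has a linearization disk of definite size. A visit to the middle of that disk increases $-\log|x|$ by an amount of order $\ell$. Jumps in the opposite direction come from orbits of $G$ which avoid the disk for a long time. We show that, apart from a negligible set, they are $O(\ell^{1-a})$ with $a>0$.

Several ideas are borrowed. Solving~(\ref{eq:H}) by linearization and Schauder's theorem is Epstein's method \cite{E}. The harmonic function in Section~\ref{sec:reg} is a device of Yoccoz \cite{Y}. Proposition~\ref{p:cancel} adapts McMullen's non-amenability argument \cite{McA}.

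\section{The Feigenbaum Function}

We fix $\epsilon\in(0,1)$. From now on $c,C$ are positive constants which depend at most on $\epsilon$ and may change from line to line. The order $\ell$ is always large in terms of $\epsilon$. Put
\[ S=\ell^{1/10},\qquad L=\sqrt{\log\ell},\qquad R=e^{3L}. \]
Thus $e^L$ exceeds every power of $\log\ell$, while $R=\ell^{o(1)}$. Multipliers are written as $\lambda=e^{-s}$ with $\delta=\Re s>0$. The half-plane of parameters $s$ carries the hyperbolic metric $|ds|/\delta$.

\subsection{Review of known facts.}

\begin{fact}[Koebe, Grunsky; see \cite{Du}]\label{f:koebe}
Let $\phi$ be univalent on $D(z_0,r)$ and let $x=|z-z_0|/r<1$.

(i) If $\phi$ omits $0$, then $|\phi'(z_0)/\phi(z_0)|\le4/r$ and
$|\log\phi(z)-\log\phi(z_0)|\le2\log\frac{1+x}{1-x}$.

(ii) The branch of $\log\frac{(z-z_0)\phi'(z)}{\phi(z)-\phi(z_0)}$ which vanishes at $z_0$ has modulus at most $\log\frac{1+x}{1-x}$.
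\end{fact}

\begin{fact}[\cite{GL}, \cite{T}]\label{f:teich}
Let $\Omega\ne\CC$ be a simply connected plane domain.

(i) Let $F_t$, $0\le t\le1$, be quasiconformal maps of $\Omega$ whose Beltrami coefficients form a $C^1$ path in $L^\infty$, with $F_0=\mathrm{id}$. Let $\nu_t$ be the derivative at $t'=t$ of the Beltrami coefficient of $F_{t'}\circ F_t^{-1}$. Then there is a $K$-quasiconformal map $\Omega\to F_1(\Omega)$ which agrees with $F_1$ on the ideal boundary and satisfies
\[ \log K\le 2\int_0^1\sup_\varphi\Bigl|\int\nu_t\varphi\Bigr|\,dt . \]
Here $\varphi$ runs over holomorphic quadratic differentials on $F_t(\Omega)$ with $\int|\varphi|=1$.

(ii) A $K$-quasiconformal self-map of $\Omega$ which is the identity on the ideal boundary moves every point by a hyperbolic distance at most $CK$.
\end{fact}

\begin{fact}[Astala \cite{A}, with the constant of \cite{EH}]\label{f:astala}
If $f$ is $K$-quasiconformal in $\CC$, conformal outside $\overline\DD$ and $f(z)=z+o(1)$ at infinity, then $|f(Y)|\le\pi K(|Y|/\pi)^{1/K}$ for measurable $Y\subset\DD$.
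\end{fact}

\begin{lem}\label{l:area}
Let $f$ be a $K$-quasiconformal homeomorphism of $\CC$, $\mathcal D$ a disk and $Y\subset\mathcal D$ measurable. Then
\[ |Y|\le CK|\mathcal D|\left(\frac{|f(Y)|}{(\diam f(\mathcal D))^2}\right)^{1/K}. \]
\end{lem}
\begin{proof}
Assume $\mathcal D=D_{1/2}$ and $\diam f(\mathcal D)=1$. Write $f=h\circ f_1$, where $f_1$ is as in Fact~\ref{f:astala} and $h$ is conformal on $f_1(\DD)\subset D_2$. The circular distortion of $f$ is at most $e^{\pi K}$, so $\dist(f(\mathcal D),f(\partial\DD))\ge e^{-CK}$. By Koebe's theorem $|h'|\ge e^{-CK}$ on $f_1(\mathcal D)$. Hence $|f_1(Y)|\le e^{CK}|f(Y)|$. Now apply Fact~\ref{f:astala}, rescaled to $D_2$, to $f_1^{-1}$.
\end{proof}

\subsection{Perturbations of the exponential map.}

Let $\mathcal U$ be the set of holomorphic functions $u$ on $D_{2S}$ with $u(0)=u'(0)=0$ and $|u|\le1$. It is convex and compact in the topology of locally uniform convergence. Suppose that
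\begin{equation}\label{eq:delta}
\tfrac13\log\ell\le\ell\delta\le3\log\ell .
\end{equation}
For $u\in\mathcal U$ define
\[ \sigma(\zeta)=1+\frac{\zeta+u(\zeta)}{\lambda}\quad(\zeta\in D_S),\qquad G=\exp\circ\,\sigma^{-1}. \]
Since $|u'|\le1/S$ on $D_S$, the map $\sigma$ is univalent. The domain $\sigma(D_S)$ of $G$ contains $D_{S/2}$, and $|\sigma^{-1}(w)|\le|w|+2$. We have $G(1)=1$ and $G'(1)=\lambda$. For $u=0$ we get
\[ \Ex_\lambda(w)=e^{\lambda(w-1)}. \]

\begin{lem}\label{l:pull}
Let $\phi$ be univalent and omit $0$ on $D(z_0,r)$, and let $\phi(z_0)=G(w)$ with $|w|<S/2$. Then there is a univalent $\tilde\phi$ on $D(z_0,(1-\ell^{-3})r)$ such that $G\circ\tilde\phi=\phi$, $\tilde\phi(z_0)=w$ and $|\tilde\phi-w|\le7\log\ell$.
\end{lem}
\begin{proof}
Take the branch with $\log\phi(z_0)=\sigma^{-1}(w)$. By Fact~\ref{f:koebe}(i) it varies by at most $2\log(2\ell^3)$ on the smaller disk, so it stays in $D_S$. Put $\tilde\phi=\sigma\circ\log\phi$.
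\end{proof}

We call $\tilde\phi$ a \emph{pull-back} of $\phi$. We never make more than $\ell$ pull-backs in succession, so less than half of the radius is lost.

\begin{lem}\label{l:lin}
Let $\rho=e^{\delta/2}$. There is a univalent map $\Psi$ on $D_\rho$ with
\[ \Psi(0)=1,\qquad\Psi(1)=0,\qquad G(\Psi(z))=\Psi(\lambda z). \]
Its range $\Delta$ satisfies $D_{\ell^{-3}}\subset\Delta\subset D_{8\log\ell}$. The map $\Psi$ depends continuously on $(s,u)$, and holomorphically in holomorphic families.
\end{lem}
\begin{proof}
Take a local linearizing map with $\Psi(0)=1$. Let $D_r$ be the largest disk to which it extends univalently without zeros. By Koebe's theorem $r<\infty$. By Lemma~\ref{l:pull} and the functional equation, $\Psi$ extends univalently to the disk of radius $(1-\ell^{-3})e^\delta r>\rho r$, with $|\Psi|<8\log\ell$. By maximality it has a zero on $|z|=r$. Rescale so that this zero is $1$.

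Koebe's theorem on $\DD$ and Fact~\ref{f:koebe}(ii) on $D_\rho$ give
\begin{equation}\label{eq:grunsky}
|\Psi'(0)|\le4,\qquad |\log(-\Psi'(1))|\le\log(5/\delta),
\end{equation}
with the branch specified in that Fact. Hence $\Delta$ contains the disk about $0$ of radius $\delta^2/40>\ell^{-3}$.

Finally, $\lambda^{-n}(G^n(0)-1)=\Psi'(0)+O(|\lambda|^n)$ uniformly when $|\lambda|^n\le\frac12$. This gives the stated dependence for $\Psi'(0)$. The other Taylor coefficients are determined from it by the functional equation.
\end{proof}

Set
\[ \Delta'=\Psi(\overline\DD),\qquad P=\{G^n(0):n\ge0\}\cup\{1\}. \]
Then $G^n(0)=\Psi(\lambda^n)$, $P\subset\Delta'$ and $G(\Delta)\subset\Delta'\subset\Delta$.

For $u=0$ no radius is lost in a pull-back. In that case the proof constructs $\Psi$ on $D_{1/|\lambda|}$ for every $0<|\lambda|<1$. It also shows that $\Psi'(0)\to-1$ as $\lambda\to0$.

\subsection{Regular indices.}\label{sec:reg}

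Let $\Lambda_s=s\ZZ+2\pi i\ZZ$. Call $s$ \emph{thick} if $|\omega|^2\ge\epsilon\,\Re s$ for every non-zero $\omega\in\Lambda_s$. For $u=0$ put $Q(\lambda)=\log(4/|\Psi'(0)|)$. This is a non-negative harmonic function on $\DD$ with $Q(0)=\log4$.

\begin{defi}
A number $\theta\in[0,1)$ is \emph{regular} if, with $s_\theta=\ell^{-1}\log\ell-2\pi i\theta$,
\begin{itemize}
\item[(R1)] $s_\theta$ is thick;
\item[(R2)] $x-2\pi i\theta$ is thick for at least half of all $x\in[\ell^{-1/4},1]$, in the measure $dx/x$;
\item[(R3)] $Q(e^{-s_\theta})\le1/\epsilon$.
\end{itemize}
An index $k$ is \emph{regular} if $[\frac k{\ell-1},\frac{k+1}{\ell-1})$ contains a regular number.
\end{defi}

\begin{lem}\label{l:count}
At least $(1-3\epsilon)(\ell-1)$ indices are regular.
\end{lem}
\begin{proof}
Let $0<x\le1$. If $x-2\pi i\theta$ is not thick, then $2\pi\dist(n\theta,\ZZ)<\sqrt{\epsilon x}$ for some $1\le n<\sqrt{\epsilon/x}$. Such $\theta$ have measure at most $\epsilon/\pi$. By Markov's inequality, (R1), (R2) and (R3) fail on sets of measure at most $\epsilon/\pi$, $2\epsilon/\pi$ and $\epsilon\log4$, respectively.
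\end{proof}

Fix a regular $k$ and a corresponding $\theta$. We look for $s$ in the form
\begin{equation}\label{eq:s}
s=\frac{v-(2k+1)\pi i}{\ell-1},\qquad
v\in V:=\{|v-\log\ell|\le\log\ell,\ \Re v\ge\tfrac13\log\ell\}.
\end{equation}
These $s$ satisfy~(\ref{eq:delta}) and lie within a bounded hyperbolic distance of $s_\theta$. Over such a distance each of the quantities $|ns+2\pi im|^2/\Re s$ changes by a bounded factor. So (R1) implies
\begin{equation}\label{eq:lattice}
\ell\Lambda_s\cap D_{2\sqrt\ell}=\{0\}.
\end{equation}
Next, use (R3) and Harnack's inequality, first in $s$ and then in the family $tu$, $|t|<4$. This gives
\begin{equation}\label{eq:radius}
|\Psi'(0)|\ge c\qquad\text{whenever }|u|\le\tfrac14 .
\end{equation}

\subsection{The fixed point.}

\begin{lem}\label{l:eta}
Let $p=\lceil\sqrt\ell\rceil$. For $0\le j\le p$ the germ $\Psi(\lambda^je^{\zeta/\ell})$ at $\zeta=0$ extends to a univalent map $\eta_j$ on $D_{\sqrt\ell}$. These maps satisfy $|\eta_j|\le15\log\ell$ and $G\circ\eta_{j-1}=\eta_j$. The map $\eta:=\eta_0$ takes a value in $P$ only at $\zeta=0$.
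\end{lem}
\begin{proof}
By~(\ref{eq:delta}) the formula defines $\eta_p$ on $D_{2\sqrt\ell}$. Suppose that $\eta_j$ has been obtained from it by pull-backs. If $\eta_j(\zeta)=\Psi(z)$, then applying $G^{p-j}$ gives $z=\lambda^je^{\zeta/\ell}$. So $\eta_j(\zeta)\in P$ implies $\zeta\in\ell\Lambda_s$, and then $\zeta=0$ by~(\ref{eq:lattice}). In particular $\eta_j$ omits $0$ when $j\ge1$, and Lemma~\ref{l:pull} provides $\eta_{j-1}$.
\end{proof}

\begin{prop}\label{p:fix}
There are $v\in V$, $u\in\mathcal U$ with $|u|\le\frac14$, and $b\in D_2$ such that
\begin{equation}\label{eq:fix}
\sigma(\zeta)=\tau\,\eta(\zeta+b),\qquad\text{where }\tau=\lambda^{-\ell}.
\end{equation}
The index $k$ can be recovered from the pair $(\lambda,u)$.
\end{prop}
\begin{proof}
Take any $(u,v)\in\mathcal U\times V$. By Koebe's theorem,
\[ \eta'(\zeta)=\eta'(0)\bigl(1+O(|\zeta|/\sqrt\ell)\bigr)\quad\text{on }D_{3S}. \]
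Also $|\eta'(0)|\le4/\sqrt\ell$, because $\eta(0)=0$ and $\eta$ omits $1$. By Rouch\'e's theorem the equation $\eta(b)=\lambda\eta'(b)$ has exactly one root $b\in D_2$. Define
\[ \tilde u(\zeta)=\frac{\eta(\zeta+b)-\eta(b)}{\eta'(b)}-\zeta,\qquad
\tilde v=\log\ell-\log(-\Psi'(1))-\log\frac{\eta'(b)}{\eta'(0)} . \]
Here $\log(-\Psi'(1))$ is the branch from~(\ref{eq:grunsky}), and the last logarithm is close to $0$.

We have $\tilde u=O(S^2/\sqrt\ell)=o(1)$ on $D_{2S}$, so $\tilde u\in\mathcal U$. Since $\eta'(0)=\Psi'(1)/\ell$, we get $e^{-\tilde v}=-\eta'(b)$. Hence $\Re\tilde v\ge\frac12\log\ell-2$. By~(\ref{eq:delta}) and~(\ref{eq:grunsky}), $|\tilde v-\log\ell|\le\log\ell$.

Thus $(u,v)\mapsto(\tilde u,\tilde v)$ is a continuous self-map of $\mathcal U\times V$. By the Schauder-Tychonoff theorem it has a fixed point. At that point~(\ref{eq:s}) gives $\lambda^{\ell-1}=-e^{-v}=\eta'(b)$, so $\lambda^\ell=\eta(b)$. The equality $u=\tilde u$ is then~(\ref{eq:fix}).

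The pair $(\lambda,u)$ determines $\tilde v=v$. It then determines $k$ modulo $\ell-1$ through~(\ref{eq:s}).
\end{proof}

From now on $s,u,b,\tau$ refer to this fixed point, unless stated otherwise. We have $\ell^{1/3}\le|\tau|\le\ell^3$ and $|\tau\eta'(0)|=1+o(1)$. By Lemma~\ref{l:eta} and Koebe's theorem,
\begin{equation}\label{eq:near0}
|\eta(\zeta)|\le\frac{2|\zeta|}{|\tau|}\ \text{ on }D_S,\qquad
\dist(0,P\setminus\{0\})\ge\frac{\sqrt\ell}{5|\tau|}.
\end{equation}

\paragraph{The mappings $H$ and $g$.}
Define
\[ H(x)=e^{-b}\bigl(\Psi^{-1}(x)\bigr)^\ell,\qquad x\in\Delta . \]
It maps $\Delta$ properly onto the disk of radius $|e^{-b}|\,|\tau|^{1/2}$, which contains $\overline\Delta$. So $H$ is polynomial-like of degree $\ell$, with critical point $1$ and critical value $0$. Write $x\goes y$ if $y$ lies on the forward orbit of $x$ under this polynomial-like map.

\begin{lem}\label{l:tower}
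(a) For $x\in\Delta$ and $n\ge0$ we have $H^{2^n}(\tau^{-n}x)=\tau^{-n}H(x)$, all iterates being defined.

(b) For $w$ in the domain of $G$ and $n\ge p$ we have $\tau^{-n-1}w\goes\tau^{-n}G(w)$.
\end{lem}
\begin{proof}
The identity $\eta(\zeta)=\Psi(e^{\zeta/\ell})$ holds on $D_{\sqrt\ell}\cap\{\Re\zeta<\frac12\log|\tau|\}$. Therefore~(\ref{eq:fix}) shows that
\begin{equation}\label{eq:assoc}
w/\tau\in\Delta\quad\text{and}\quad H(w/\tau)=G(w)\qquad\text{if }|G(w)|\le15\log\ell .
\end{equation}
This applies to all $w\in\Delta$. On $\Delta$ we also have $H\circ G=\lambda^\ell H=H/\tau$. This proves (a) for $n=1$, and induction gives the rest.

For (b), let $w=\sigma(\zeta)$, so that $w/\tau=\eta_0(\zeta+b)$. Use~(\ref{eq:assoc}) with (a) $p$ times, and then (a) once more:
\[ \tau^{-n}\eta_0(\zeta+b)\goes\tau^{p-n}\eta_p(\zeta+b)\goes\tau^{p-n}e^{-b}\lambda^{p\ell}e^{\zeta+b}=\tau^{-n}G(w).\qedhere \]
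\end{proof}

By (a), $H$ solves~(\ref{eq:H}) and $0$ lies in its filled Julia set $K(H)$, which is thus connected. Put
\[ g(z)=\Psi^{-1}(e^{-b}z^\ell),\qquad g:\{z: e^{-b}z^\ell\in\Delta\}\to D_\rho . \]
This map is polynomial-like, and it satisfies~(\ref{eq:g}) by~(\ref{eq:assoc}). Moreover $\Psi$ conjugates $g$ to $H$, and
\begin{equation}\label{eq:K}
K(g)=\{z:e^{-b}z^\ell\in K(H)\}.
\end{equation}

\section{Dynamics near an almost neutral point}

The goal of this section is to show that very few orbits of $G$ need time comparable to $\ell$ to enter $\Delta$.

\begin{theo}\label{t:slow}
There is $a=a(\epsilon)\in(0,\frac18)$ such that, for $N=\lceil\ell^{1-2a}\rceil$, the set
\[ \mathcal N=\{w:\ |G^j(w)|<2R\text{ for }0\le j\le N,\ \ G^N(w)\notin\Delta\} \]
has area at most $\ell^{-30}$.
\end{theo}

We first treat $\Ex_\lambda$. It is conjugate to a strongly attracting exponential map with dilatation about $1/\delta$. Combined with Lemma~\ref{l:area}, that is not enough: we need to save a power of $\ell$ in the dilatation.

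\subsection{Cancellation in the basin.}

In this subsection $u=0$, and $s$ is any point of the right half-plane. The basin $\Omega_s$ of the fixed point $1$ of $\Ex=\Ex_\lambda$ is well known to be a simply connected domain. Extend $\Psi^{-1}$ to $E:\Omega_s\to\CC$ by the rule $E\circ\Ex=\lambda E$. This function has no critical points. Let $\xi=\log E$.

\begin{prop}\label{p:cancel}
There is $\gamma=\gamma(\epsilon)\in(0,1)$ such that for every thick $s$ and every integrable holomorphic quadratic differential $\varphi$ on $\Omega_s$,
\[ \Bigl|\int_{\Omega_s}\frac{d\bar\xi}{d\xi}\,\varphi\Bigr|\le(1-\gamma)\int_{\Omega_s}|\varphi| . \]
\end{prop}

\paragraph{Proof of Proposition~\ref{p:cancel}.}
Give $\Omega^*=\Omega_s\setminus E^{-1}(0)$ the flat metric $|d\xi|/\sqrt\delta$. Integrals below refer to its area. Write $\varphi=f\,d\xi^2/\delta$ and normalize so that $\int|f|=1$ and $\int f=1-\alpha^2$, where $0\le\alpha\le1$. We must show that $\alpha\ge c$. The Cauchy-Schwarz inequality gives
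\begin{equation}\label{eq:im}
\int|\Im f|\le\Bigl(\int(|f|-\Re f)\int(|f|+\Re f)\Bigr)^{1/2}\le2\alpha .
\end{equation}

\subparagraph{Cells.}
The function $\xi$ induces a local isometry $\varpi$ from $\Omega^*$ to the torus $\CC/\Lambda_s$, which has area $2\pi$ in this metric. Iterates of $\Ex$ are coverings over $\CC\setminus P$, so $\varpi$ is a covering over the torus punctured at $0$.

Since $s$ is thick, $\Lambda_s$ has a fundamental parallelogram with vertices in $\Lambda_s$ and shape bounded in terms of $\epsilon$. We call the lifts of its interior \emph{cells}. Joining centers of cells across their sides gives a $4$-regular graph $\Gamma$ embedded in $\Omega^*$. A cell is \emph{special} if one of its corners is an actual point of $\Omega^*$.

Let $m(T)$ be the value of $|f|$ at the center of a cell $T$. By the mean value property $\sum m(T)<\infty$. The sum of $f$ over the fibers of $\varpi$ is holomorphic and integrable on the punctured torus. It has at most one simple pole, so it is constant. Hence
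\begin{equation}\label{eq:c1}
\sum_T m(T)\ge\frac{1-\alpha^2}{2\pi}.
\end{equation}
On a compact subset of a domain, the oscillation of a holomorphic function is bounded by a multiple of the $L^1$ norm of its imaginary part. Applying this to pairs of adjacent cells and using~(\ref{eq:im}), we get
\begin{equation}\label{eq:c2}
\sum_{\text{edges }TT'}|m(T)-m(T')|\le C\alpha .
\end{equation}

\subparagraph{Special cells.}
For each zero of $E$, take the largest neighborhood which $E$ maps univalently onto a round disk centered at $0$. These neighborhoods are pairwise disjoint. Let $Z$ be their union. On each of them $f$ is a holomorphic function of $E$ which vanishes at $0$, so its integral is zero. Thus
\[ \int_Z|f|=\int_Z(|f|-\Re f)\le\alpha^2 . \]

Every point $x\in\varpi^{-1}(0)$ belongs to $Z$. This is clear if $x\in P$. Otherwise the orbit of $x$ eventually enters $P$. Its last point outside $P$ lies in a component of $\Ex^{-1}(\Psi(\DD))$ other than $\Psi(D_{1/|\lambda|})$. That component misses $P$ and is mapped by $E$ univalently onto a round disk centered at $0$. So it pulls back univalently to a neighborhood of $x$ contained in $Z$.

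It follows that $Z$ contains the half-disk $\{\Re\xi<\Re\xi(x)\}$ of a definite flat radius about $x$. Apply the oscillation bound to the block $U$ of four cells around $x$. For each of these cells we get
\[ m(T)\le C\int_U|\Im f|+C\int_{U\cap Z}|f| . \]
The blocks overlap boundedly, so
\begin{equation}\label{eq:c3}
\sum_{T\text{ special}}m(T)\le C\alpha .
\end{equation}

\subparagraph{The other cells form a forest.}
A cycle in $\Gamma$ is a Jordan curve, and its interior is relatively compact in $\Omega_s$. Take the component of $\Omega^*\setminus\Gamma$ which adjoins an edge of the cycle from inside. On it $|E|$ is bounded below, so it is relatively compact in $\Omega^*$. Then $\varpi$ maps it properly, hence homeomorphically, onto the open parallelogram centered at $0$. So it contains a point of $\varpi^{-1}(0)$, and the cells at the ends of the edge are special.

Consequently, any finite set of $n$ non-special cells spans at most $n$ edges, and at least $2n$ edges leave it. Let $m'$ equal $m$ on non-special cells and $0$ on special ones. Apply the last remark to the sets $\{m'>t\}$ and integrate over $t>0$. By~(\ref{eq:c2}) and~(\ref{eq:c3}),
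\[ 2\sum_Tm'(T)\le\sum_{\text{edges }TT'}|m'(T)-m'(T')|\le C\alpha . \]
Together with~(\ref{eq:c1}) and~(\ref{eq:c3}) this gives $1-\alpha^2\le C\alpha$, so $\alpha\ge c$. \qed

\subsection{The estimate for the exponential map.}

Put $a=\gamma/32$ and $N=\lceil\ell^{1-2a}\rceil$.

\begin{prop}\label{p:exp}
For $s$ as in~(\ref{eq:s}) and $u=0$, the set
$Y=\{w\in D_\ell:\Ex_\lambda^N(w)\notin\Psi(\DD)\}$
has area at most $\ell^{-100}$.
\end{prop}

\paragraph{Proof of Proposition~\ref{p:exp}.}
\subparagraph{A model.}
Fix a large absolute constant $M$. Let $s_0=2M-2\pi i\theta$ and $\lambda_0=e^{-s_0}$, and write $\Ex_0,\Omega_0,\Psi_0$ for the corresponding objects. In the coordinate $z=\lambda_0w$ the map is $z\mapsto\lambda_0e^{-\lambda_0}e^z$. The preimage of $\{|z|<M\}$ is a left half-plane $\mathcal L$ which contains $\{|z|\le2M\}$. So $\mathcal L\subset\Omega_0$, and $\Ex_0(\mathcal L)$ lies within a bounded hyperbolic distance of the fixed point.

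Tile $\CC\setminus\mathcal L$ by squares of side $2\pi$ in the coordinate $z$. Let $q_n$ be the supremum, over these squares, of the proportion of points whose $n$-th iterate is not in $\mathcal L$. Each square is mapped onto a round annulus of inner radius at least $M$, and its area is carried to $|z|^{-2}dx\,dy$. On any square meeting the annulus this density is constant up to a factor $1+O(1/M)$. All those squares lie in the right half-plane. Hence $q_{n+1}\le(\frac12+O(1/M))q_n$, and
\begin{equation}\label{eq:model}
q_n\le(2/3)^n .
\end{equation}

Uniformize $(\Omega_0,1)$ by $(\DD,0)$. By the Schwarz-Pick lemma, $\Ex_0$ sends a point of modulus $r$ to one of modulus at most $r(r+|\lambda_0|)/(1+|\lambda_0|r)$. So a point at hyperbolic distance at most $T$ from $1$ enters $\Psi_0(\DD)$ within $C(T+1)$ steps.

\subparagraph{Deformation.}
Given $s',s''$, consider the real-linear map of the $\xi$-plane which fixes $2\pi i$ and sends $s'$ to $s''$. It defines an invariant conformal structure on $\Omega_{s'}$, which we extend by the standard one. Let $F_{s's''}$ be the straightening map fixing $0$ and $1$.

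The conjugated map is a holomorphic universal covering of $\CC\setminus\{0\}$ which fixes $1$ with multiplier $e^{-s''}$. So it is the exponential map with parameter $s''$. The conjugacy matches the disks $\Psi(\DD)$, and the logarithm of its dilatation is the hyperbolic distance from $s'$ to $s''$. Along a path of parameters, the differential $\nu$ of Fact~\ref{f:teich} equals $\frac{\dot s}{2\delta}\frac{d\bar\xi}{d\xi}$.

Let $s_1=\ell^{-1/4}-2\pi i\theta$ and $F=F_{s_0s_1}$. The dilatation of $F$ is $2M\ell^{1/4}$. By (R2), the thick part of the segment $[s_0,s_1]$ has hyperbolic length at least $\frac18\log\ell$. Proposition~\ref{p:cancel} and Fact~\ref{f:teich}(i) give a map $\tilde F:\Omega_0\to\Omega_{s_1}$ with the same ideal boundary values as $F$ and dilatation at most $2M\ell^{1/4-\gamma/8}$.

By Fact~\ref{f:teich}(ii), $F^{-1}\circ\tilde F$ moves points by a hyperbolic distance at most $C\sqrt\ell$. So setting $\tilde F=F$ off $\Omega_0$ gives a homeomorphism of $\CC$. It is quasiconformal by the Rickman-Bers gluing lemma \cite[Lemma~2]{DH}. Its dilatation is unchanged, since $|\CC\setminus\Omega_0|=0$ by~(\ref{eq:model}). Therefore
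\[ f=(F_{s_1s}\circ\tilde F)^{-1} \]
is $K$-quasiconformal with $K=\ell^{1-\gamma/8}=\ell^{1-4a}$.

\subparagraph{Conclusion.}
Let $w\in Y$ and $y=F_{s_0s}^{-1}(w)$. Then $\Ex_0^N(y)\notin\Psi_0(\DD)$. Either $f(w)=y\notin\Omega_0$, or the two points are within hyperbolic distance $C\sqrt\ell$ in $\Omega_0$, and so are their iterates. In the second case, if the orbit of $f(w)$ is in $\mathcal L$ at time $n$, then the orbit of $y$ is in $\Psi_0(\DD)$ by time $n+C\sqrt\ell$. In both cases the orbit of $f(w)$ stays outside $\mathcal L$ up to time $\lceil N/2\rceil$.

The map $\Ex_\lambda$ has a fixed point $x\ne1$ with $|x|\le C$, by Hurwitz's theorem and compactness of $\{\frac12\le|\lambda|\le1\}$. The points $x$ and $x+2\pi i/\lambda$ lie outside the basin, where $f$ is a conjugacy. So their images under $f$ differ by a non-zero period of $\Ex_0$. Hence $\diam f(D_\ell)$ is at least the side of a square of the tiling, and~(\ref{eq:model}) gives
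\[ |f(Y)|\le C(2/3)^{N/2}(\diam f(D_\ell))^2 . \]
By Lemma~\ref{l:area}, $|Y|\le C\ell^3(2/3)^{N/(2K)}$. Since $N/K\ge\ell^{2a}$, the Proposition follows. \qed

\subsection{Proof of Theorem~\ref{t:slow}.}

Keep $s$ fixed and replace $u$ by $tu$, where $|t-1|<3$. Denote the resulting objects by $\sigma_t,G_t,\Psi_t,\Delta_t$. Thus $t=1$ gives $G$ and $t=0$ gives $\Ex_\lambda$. By S{\l}odkowski's theorem \cite{S}, the holomorphic motion $\Psi_t\circ\Psi^{-1}$ of $\Delta$ extends to a holomorphic motion $\iota_t$ of $\CC$.

Let $w\in\mathcal N$ and $w_j=G^j(w)$. The function $w_N(t)=\iota_t(w_N)$ avoids $\Delta_t$, so it omits $0$ and $1$. By Schottky's theorem $|w_N(t)|\le(CR)^C<\ell$ for $|t-1|<5/2$. Going backwards, define
\[ w_{j-1}(t)=\sigma_t(\log w_j(t)),\qquad w_{j-1}(1)=w_{j-1}. \]

To justify this, suppose that $w_j(t)\in D_\ell\setminus\Delta_t$ on a disk centered at $t=1$. By Lemma~\ref{l:lin}, the function $\log w_j(t)$ takes values in the strip $|\Re\zeta|\le3\log\ell$. So it varies by at most $C\log^2\ell$ on the concentric disk smaller by the factor $1-\ell^{-3}$. As $|\log w_j(1)|\le2R+2$, it stays in $D_S$ there. Thus $w_{j-1}(t)$ is defined. It lies in $D_\ell\setminus\Delta_t$, because $G_t(\Delta_t)\subset\Delta_t$. After $N$ steps the radius still exceeds $2$.

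Suppose that two points of $\mathcal N$ give the same value $w_0(t)$ at some $t$. Then all their $w_j(t)$ agree at this $t$. Since $\iota_t$ is injective, the two functions $w_N(\cdot)$ coincide. By uniqueness of lifts so do all $w_j(\cdot)$, and the two points are equal.

So $w\mapsto w_0(t)$, together with the fixed points $0$ and $1$, is a holomorphic motion over $D(1,2)$. Its value at $t=0$ extends to a $3$-quasiconformal map of $\CC$ which fixes $0,1$ and sends $\mathcal N$ into the set $Y$ of Proposition~\ref{p:exp}. Lemma~\ref{l:area} with $\mathcal D=D_{2R}$ gives $|\mathcal N|\le CR^2\ell^{-100/3}\le\ell^{-30}$. \qed

\section{Induced maps}

Put $B=\ell^{1-a}$ and consider the fundamental annulus
\[ A=\{R/|\tau|\le|w|<R\}. \]
The \emph{depth} of a point $x\ne0$ is $d(x)=-\log|x|$. Write $x=\tau^{-n}w$ with $w\in A$. Then $d(x)\le(n+1)\log|\tau|$. If $d(x)\ge B$, then $n\ge N+p+3$, so Lemma~\ref{l:tower}(b) can be applied $N+2$ times in succession.

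\begin{defi}
A \emph{chart} at $x$ is a univalent map $\phi:D(\zeta_0,L)\to\CC\setminus\{0\}$ such that $\phi(\zeta_0)=x$ and $\phi(\zeta)\goes e^\zeta$ for all $\zeta$. Its \emph{depth} is $-\Re\zeta_0$ and its \emph{size} is $|\phi'(\zeta_0)/\phi(\zeta_0)|$.
\end{defi}

By Fact~\ref{f:koebe}(i), the size of a chart is at most $4/L$.

\subsection{Jumps towards large scales.}

Write $w_j=G^j(w)$. We call $w$ \emph{slow} if $w_j\in A\setminus\Delta'$ for $0\le j\le N+2$.

\begin{lem}\label{l:chart}
Let $x=\tau^{-n}w$, where $w\in A$ is not slow and $d(x)\ge B$. Then there is a chart at $x$ of depth at least $d(x)-B/2$.
\end{lem}
\begin{proof}
Let $j\le N+2$ be the first time with $w_j\notin A\setminus\Delta'$.

\emph{Case $w_j\notin A$.} Here $j\ge1$. Put $\zeta_0=\sigma^{-1}(w_{j-1})$ and let $\phi_{j-1}=\sigma$ on $D(\zeta_0,2L)$. The function $G\circ\phi_{j-1}=e^\zeta$ does not vanish. Its modulus is either everywhere above $e^L$ or everywhere below $e^{5L}/|\tau|$. By Lemma~\ref{l:lin} and~(\ref{eq:near0}) it avoids $P$. So $\phi_{j-1}$ and its successive pull-backs $\phi_i$ along the orbit of $w$ omit $0$.

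\emph{Case $w_j\in A\cap\Delta'$.} Put $\phi_j(\zeta)=\Psi(e^{(\zeta+b)/\ell})$ on a disk $D(\zeta_0,2L)$ with $\phi_j(\zeta_0)=w_j$. This is defined since $e^{2L/\ell}<\rho$, and $H\circ\phi_j=e^\zeta$. Pull back along the orbit of $w$. Suppose that $\phi_i(\zeta_1)=0$ for some $0\le i\le j$. Then $\phi_j(\zeta_1)=\Psi(\lambda^{j-i})$, so
\[ \phi_j(\zeta)=\Psi\bigl(\lambda^{j-i}e^{(\zeta-\zeta_1)/\ell}\bigr). \]
By uniqueness of local inverses, $\phi_i(\zeta)=\eta(\zeta-\zeta_1)$. Now~(\ref{eq:near0}) gives $|w_i|\le4L/|\tau|$, contrary to $w_i\in A$. So again all pull-backs omit $0$.

In both cases we obtain a univalent $\phi_0$ on $D(\zeta_0,L)$ which omits $0$, with $\phi_0(\zeta_0)=w$ and $\Re\zeta_0\le R+2$. Lemma~\ref{l:tower} gives $\tau^{-n}\phi_0(\zeta)\goes\tau^{j-n}e^\zeta$. After a translation of $\zeta$ this is a chart at $x$. Its depth is at least
\[ d(x)-(N+3)\log|\tau|-R-2\ge d(x)-B/2.\qedhere \]
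\end{proof}

\begin{lem}\label{l:slow}
For measurable $Y\subset A$, the slow points with $w_{N+1}\in Y$ form a set of area at most $\ell^{-23}|Y|$.
\end{lem}
\begin{proof}
If $w$ is slow, then $y=w_{N+1}\notin\Delta$, because $G(\Delta)\subset\Delta'$. By~(\ref{eq:radius}) and Koebe's theorem, $\dist(\Delta',\partial\Delta)\ge c\delta^2>2\ell^{-3}$. So $D(y,2\ell^{-3})$ misses $\Delta'\supset P$, and Lemma~\ref{l:pull} gives an inverse branch of $G^{N+1}$ on $D(y,\ell^{-3})$ which sends $y$ to $w$.

The image of this branch lies in $\mathcal N$. Different points $w$ over the same $y$ give disjoint images. By Theorem~\ref{t:slow},
\[ \pi\ell^{-6}\sum_{w\text{ slow},\ w_{N+1}=y}|(G^{N+1})'(w)|^{-2}\le\ell^{-30}. \]
Integrate over $y\in Y$.
\end{proof}

\subsection{Jumps towards small scales.}

Let $L_1=10^{-4}L$.

\begin{lem}\label{l:jump}
Every disk $\mathcal D\subset\{\Re\zeta\le-B\}$ of radius $L_1/8$ contains a set of area at least $c\log^{-3}\ell$ with the following property. For each $\zeta$ in this set there is a chart at $e^\zeta$ of depth at least $-\Re\zeta+0.6\,\ell$ and size at least $\ell^{-3}$.
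\end{lem}
\begin{proof}
Consider the numbers $\log r-n\log|\tau|$ with $n\in\ZZ$ and $4|\tau|^{-1}\log^2\ell\le r\le\frac12$. They cover the real line except for gaps of length $o(L)$. Choose one within $o(L)$ of the real part of the center of $\mathcal D$. Then $n\ge0$.

Put $\psi(y)=\Psi(e^{-y/\ell})$ for $\Re y>0$. By~(\ref{eq:near0}), $|\psi(\log^2\ell)|\le r/2$. By Fact~\ref{f:koebe}(i), $|\psi(3\ell)|\ge\frac12\ge r$. So $|\psi|$ crosses $[r/2,r]$ as $y$ runs over $[\log^2\ell,3\ell]$, an interval of logarithmic length below $2\log\ell$. Hence this interval contains a point $y_0$ with
\[ r/2\le|\psi(y_0)|\le r,\qquad y_0\,|\psi'(y_0)/\psi(y_0)|\ge\frac1{3\log\ell}. \]
Since $y_0<\pi\ell$, the map $\psi$ is univalent and omits $0$ on $D(y_0,y_0)$. By Fact~\ref{f:koebe}(i), a branch of $\log(\tau^{-n}\psi)$ maps $D(y_0,y_0/2)$ into $\mathcal D$. By Koebe's theorem its derivative there has modulus at least $c/(y_0\log\ell)$.

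Let $W=\Psi(\{\frac14<|z|<\frac12\})$. It lies in $\{\frac19\le|w|\le9\}$, and $|W|\ge c$ by~(\ref{eq:radius}). Consider the set of $y$ such that $\tau^me^{-b-y}\in W$ for some $m\in\ZZ$. It is invariant under the lattice $\ZZ\log\tau+2\pi i\ZZ$. This lattice has a rectangular fundamental domain with sides $\log|\tau|$ and $2\pi$, both much smaller than $y_0$. So the set meets $D(y_0,y_0/2)$ in area at least $cy_0^2/\log\ell$. The image of this intersection in $\mathcal D$ has area at least $c\log^{-3}\ell$.

For $y$ in the intersection we have $m\ge0$. Write $\tau^me^{-b-y}=\Psi(z)$ with $\frac14<|z|<\frac12$. Two applications of Lemma~\ref{l:tower}(a) give
\[ \tau^{-n}\psi(y)\goes\tau^{-n}e^{-b-y}=\tau^{-n-m}\Psi(z)\goes\tau^{-n-m}e^{-b}z^\ell . \]
Let the logarithm of the last expression vary in a disk of radius $L$. Then $z$ and $y$ vary univalently, by $O(L/\ell)$. So $\tau^{-n}\psi(y)$, as a function of this logarithm, is a chart. Its depth is at least $n\log|\tau|+\ell\log2-2$, whereas the point itself has depth at most $(n+1)\log|\tau|$. By~(\ref{eq:radius}) its size is at least $c/(\ell y_0\log\ell)\ge\ell^{-3}$.
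\end{proof}

\section{The drift}

\subsection{Marked squares.}

Dyadic squares let us combine charts without accumulating distortion constants.

\begin{defi}
A \emph{marked square} is a pair $(T,\chi)$, where $T$ is a half-open square with center $z_T$ and side $h$, the map $\chi$ is univalent on $D(z_T,10h)$, and
\[ L_1\le h|\chi'(z_T)|\le10L_1 . \]
Its \emph{depth} is $-\sup_T\Re\chi$. A marked square $(\hat T,\hat\chi)$ is a \emph{successor} of $(T,\chi)$ if $\hat T$ is a proper dyadic subsquare of $T$ and $e^{\chi(z)}\goes e^{\hat\chi(z)}$ on $\hat T$.
\end{defi}

\begin{lem}\label{l:succ}
Let $(T,\chi)$ be marked and $z\in T$. Suppose that $e^{\chi(z)}$ has a chart of depth $t$ and size $\varsigma$. Then $z$ lies in a successor of depth at least $t-L$ and side at least $c\varsigma h$.
\end{lem}
\begin{proof}
Let $\phi$ be the chart, and take the branch with $\log\phi(\zeta_0)=\chi(z)$. On $D(\zeta_0,L/2)$ it varies by less than $3$. So $\psi=\chi^{-1}\circ\log\phi$ is defined and univalent there, and $q:=|\psi'(\zeta_0)|$ is comparable to $\varsigma h/L$. The inverse $\hat\chi=\psi^{-1}$ is univalent on $D(z,Lq/8)$.

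Since $\varsigma\le4/L$, there is a proper dyadic subsquare $\hat T\ni z$ with side in $[2L_1q,4L_1q)$. By Koebe's theorem $(\hat T,\hat\chi)$ is marked, and it has the required properties.
\end{proof}

Fix $m\ge0$ and let $X=H^{-m}(\Delta)$. This is a neighborhood of $0$. If $x\goes y$ and $y\in X$, then $x\in X$. Call a point $z$ of a marked square \emph{bad} if $e^{\chi(z)}\notin X$. A bad point remains bad in any successor which contains it.

Let $\beta(t)$ be the supremum of the proportion of bad points over all marked squares of depth at least $t$. The function $\beta$ is non-increasing, is at most $1$, and vanishes for large $t$.

\begin{lem}\label{l:refine}
A marked square $(T,\chi)$ of depth at least $t\ge B$ has pairwise disjoint successors of depth at least $t-B$ such that the bad points outside them have area at most $\ell^{-1}\beta(t-B)|T|$.
\end{lem}
\begin{proof}
Write $e^{\chi(z)}=\tau^{-n}w$ with $w\in A$. If $w$ is not slow, Lemmas~\ref{l:chart} and~\ref{l:succ} give a successor of depth at least $t-B$ which contains $z$. Keep the maximal squares among these, with one marking for each. It remains to estimate the bad points for which $w$ is slow.

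Since $\diam\chi(T)\le CL$, at most two values of $n$ occur. Fix one, and let
\[ Y=\{y\in A:\tau^{N+1-n}y\notin X\}. \]
In the logarithmic coordinate, $\tau^{N+1-n}A$ is covered by $C\log\ell$ squares of side $L_1$. Marked by the identity, they have depth at least $t-B$. So
\[ |Y|\le CR^2L^2(\log\ell)\,\beta(t-B)\le\ell\,\beta(t-B). \]

If $w$ is slow and $\tau^{-n}w\notin X$, then $w_{N+1}\in Y$ by Lemma~\ref{l:tower}(b). By Lemma~\ref{l:slow} such $w$ have area at most $\ell^{-22}\beta(t-B)$. As $|w|\ge\ell^{-3}$, their area in the logarithmic coordinate is at most $\ell^{-16}\beta(t-B)$. Finally, $\exp$ is at most $CL$-to-one on $\chi(T)$, and $|\chi'|\ge cL/h$ on $T$. The claim follows.
\end{proof}

\subsection{The recursive estimate.}

\begin{prop}\label{p:drift}
With $t_0=\ell^{1-a/2}$, we have $\beta(t)\le e^{1-t/t_0}$ for all real $t$ and all $m$.
\end{prop}
\begin{proof}
Let $(T,\chi)$ have depth at least $t\ge t_0$. By Koebe's theorem, $\chi(T)$ contains a disk of radius $L_1/8$, and $|\chi'|\le CL/h$ on $T$. Apply Lemmas~\ref{l:jump} and~\ref{l:succ} and keep the maximal squares. We obtain pairwise disjoint successors of depth at least $t+\ell/2$ and side at least $\ell^{-4}h$. We call them \emph{deep}. They cover a proportion at least $q:=c\log^{-4}\ell$ of $T$.

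Separately, apply Lemma~\ref{l:refine} to $T$, then to all the resulting successors, and so on, for $\nu=\lceil6\log\ell\rceil$ rounds. This is possible because $\nu B\le t_0$. The squares of the last round have depth at least $t-\nu B$ and side at most $2^{-\nu}h<\ell^{-4}h$. So each of them is either contained in a deep square or disjoint from all deep squares. The bad points outside the squares of the last round have area at most $\nu\ell^{-1}\beta(t-\nu B)|T|$.

Count the bad points in the deep squares, in the remaining squares of the last round, and elsewhere. Since $\beta$ is non-increasing, we get
\begin{equation}\label{eq:rec}
\beta(t)\le q\,\beta(t+\ell/2)+(1-q+\nu/\ell)\,\beta(t-\nu B),\qquad t\ge t_0 .
\end{equation}

The number $\Lambda=\sup_t\beta(t)e^{t/t_0}$ is finite. Suppose that $\Lambda>e$. Then the supremum can be taken over $t\ge t_0$, and~(\ref{eq:rec}) gives
\[ 1\le q\,e^{-\ell/(2t_0)}+(1-q+\nu/\ell)\,e^{\nu B/t_0}. \]
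But $\ell/t_0\to\infty$, while $\nu/\ell$ and $\nu B/t_0$ are $o(q)$. So the right-hand side is $1-q+o(q)<1$, a contradiction.
\end{proof}

\subsection{Main Theorems.}

By Lemma~\ref{l:count}, used with $\epsilon/3$ in place of $\epsilon$, it suffices to consider regular indices.

By the Straightening Theorem \cite{DH}, $g$ is hybrid equivalent to a polynomial $z^\ell+c$. By~(\ref{eq:g}) this polynomial is hybrid equivalent to its own renormalization of period two. In particular it is infinitely renormalizable, so its filled Julia set has empty interior; see \cite[Theorem~8.1]{McR}, whose proof applies in every degree. Thus $J(g)=K(g)$.

\paragraph{Proof of Theorem~\ref{m2}.}
Claim (1) follows from the construction of $g$ and from~(\ref{eq:s}).

For claim (2), apply Proposition~\ref{p:drift} to squares of side $L_1$ marked by the identity, and let $m\to\infty$. In the strip $-t-L_1\le\Re\zeta\le-t$, the periodic set $\{\zeta:e^\zeta\notin K(H)\}$ has density at most $e^{1-t/t_0}$. Substitute $z=e^{(\zeta+b)/\ell}$ and use~(\ref{eq:K}):
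\[ |D_r\setminus J(g)|\le C\int_0^rx^{1+\ell/t_0}\,dx\le C\ell^{-a/2}\,r^{2+\ell^{a/2}} . \]
This is (2) with $\kappa=a/3$.

For claim (3), let $h$ be a hybrid conjugacy between two of our solutions $H$ and $\hat H$. It fixes $0$. Its Beltrami coefficient $\mu$ vanishes almost everywhere on $K(H)$, so by the density estimate above $|\mu(x)|/|x|^2$ is integrable near $0$. By the Teichm\"uller-Wittich-Belinskii theorem \cite[V.6]{LV}, $h(x)/x$ has a finite limit $\omega\ne0$ at $0$.

By Lemma~\ref{l:tower}(a), $h(\tau^{-n}e^{-b})=\hat\tau^{-n}e^{-\hat b}$. Hence $\tau=\hat\tau$ and $\omega=e^{b-\hat b}$. For small $x\in K(H)$ the same lemma gives
\[ \tau^nh(\tau^{-n}H(x))=\hat H(\tau^nh(\tau^{-n}x)). \]
In the limit $\omega H(x)=\hat H(\omega x)$, and by the identity theorem this holds near $0$. By~(\ref{eq:assoc}) and analytic continuation, $\omega G(w)=\hat G(\omega w)$ on $\Delta$. The orbits of $0$ under $G$ and $\hat G$ both tend to $1$, so $\omega=1$ and $G=\hat G$. Thus the two solutions have the same $(\lambda,u)$, and by Proposition~\ref{p:fix} the same index. \qed

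\paragraph{Proof of Theorem~\ref{m1}.}
Take the straightenings of the maps of Theorem~\ref{m2}. By claim (3) no two are affinely conjugate. Quasiconformal maps preserve sets of positive area, so by claim (2) their Julia sets have positive area. \qed

\end{document}
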